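\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\TV}{\operatorname{TV}}

\begin{document}

\begin{center}
\large An explicit index in the generalized Margulis lemma
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that under a lower Ricci curvature bound, the group generated by the sufficiently short loops at a point has a nilpotent subgroup whose index is at most the exponential of a polynomial in the dimension.
\end{abstract}

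\section{Introduction}

For $n\geq 2$ and $K\in\mathbb{R}$, let $\mathfrak{M}_{Ric}(n,K)$ be the class of complete connected $n$-dimensional Riemannian manifolds with Ricci curvature $\geq K$. For $o\in M$, let $\Gamma_\varepsilon(M,o)\leq\pi_1(M,o)$ be generated by the loops of length $\leq\varepsilon$. Kapovitch and Wilking proved Gromov's conjecture that for small $\varepsilon$ this group is virtually nilpotent, and they bounded the index in terms of $n$ \cite{KW}. Their proof is by contradiction and gives no information on the size of the bound. We provide an explicit one.

\begin{thm}\label{main}
\rm There is a universal constant $C$ with the following property. For each $n$ there is $\varepsilon>0$ such that for all $M\in\mathfrak{M}_{Ric}(n,-(n-1))$ and $o\in M$, the group $\Gamma_\varepsilon(M,o)$ has a nilpotent normal subgroup of index at most
\[ \exp(Cn^{69}). \]
\end{thm}

The earlier results for sectional curvature \cite{FY,KPT}, the approach through approximate groups \cite{BGT}, and the extension to RCD spaces \cite{DSZZ} also rest on compactness arguments. Xu made explicit a different theorem of \cite{KW}, bounding the number of generators by $n^{n^{20n}}$ in non-negative Ricci curvature \cite{Xu}. We know of no earlier explicit bound for the index, even for closed manifolds of positive Ricci curvature.

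\begin{cor}\label{nonneg}
\rm If $M\in\mathfrak{M}_{Ric}(n,0)$, then every finitely generated subgroup of $\pi_1(M)$ has a nilpotent normal subgroup of index at most $\exp(Cn^{69})$.
\end{cor}

\begin{rem}
\rm Products of flat Klein bottles show that the index grows at least exponentially in $n$. One cannot replace ``nilpotent'' by ``abelian'', even for closed manifolds of positive Ricci curvature \cite{BNS}. We have not tried to optimize the exponent. The constant $C$ can be computed from the proof, but the number $\varepsilon$ in Theorem \ref{main} is inherited from \cite{KW} and is not explicit. It plays no role in Corollary \ref{nonneg}.
\end{rem}

The geometric content of the paper is the next result, in which all constants are explicit. Theorem \ref{main} follows from it, \cite{KW}, and the classification of finite simple groups.

\begin{thm}\label{abelian}
\rm There is a universal $C$ such that the following holds with $Z=\exp(Cn^{23})$. Let $N\in\mathfrak{M}_{Ric}(n,-1)$, let $\Lambda$ be an abelian group acting freely and properly discontinuously on $N$ by isometries, and let $H$ be a group of isometries that normalizes $\Lambda$. Assume that each of $\Lambda$ and $H$ is generated by elements moving a given point $o$ at most $1/Z$. Then $\Lambda$ has a finite series of $H$-invariant subgroups such that the elements of $H$ acting trivially on all its factors form a subgroup of index $\leq Z$.
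\end{thm}

The strategy comes from Zamora's bound on the drop of the first Betti number under collapse \cite{Z}. He works with a subgroup of $H_1$ that is visible from every point, examines it at a regular point, and controls it by comparing the dimension of an abelian cover with that of the base. There, the subgroup is supplied by \cite{KW} and the dimensions are those of blow-ups. We measure dimension at each scale with the heat kernel instead. Comparing cover and base then shows that new short generators appear at only polynomially many scales. At the remaining scales we prove that one subgroup is visible from most points, and we use these subgroups to bound the action of $H$.

\begin{qu}
\rm Can $\varepsilon$ in Theorem \ref{main} be made explicit? Can the index be taken to be $\exp(Cn\log n)$?
\end{qu}

\section{Preliminaries}

This section contains the estimates needed for Theorem \ref{abelian} and the group theory needed for Theorem \ref{main}. Manifolds belong to $\mathfrak{M}_{Ric}(n,-1)$ unless stated otherwise, and times lie in $(0,1/10]$. The letter $C$ denotes universal constants that may change from line to line. Functions on a manifold are identified with their lifts to its covers, and tangent spaces are identified through covering maps.

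\subsection{Heat kernels}

Let $p_t$ be the kernel of $P_t=e^{t\Delta}$ and $X_t$ the corresponding Brownian motion. Set $a(t)=1-e^{-2t}\in[t,2t]$. We write $\TV\in[0,1]$ for the total variation distance. The differentiations and integrations by parts below are justified on non-compact manifolds by the Gaussian bounds of \cite{LY} and the usual cut-off functions.

\begin{thm}\label{harnack}
\rm (Li--Yau \cite{LY}) For $t<t'$ and all $x,y,z$,
\[ p_t(x,z)\leq p_{t'}(x,y)\,(t'/t)^n\exp\Big(\frac{d(y,z)^2}{2(t'-t)}+2n(t'-t)\Big). \]
In particular $\TV(p_t(x,\cdot),p_{t'}(x,\cdot))\leq Cn(t'-t)/t$, and $p_t\leq Cp_{t'}$ if $t'\leq(1+4/n)t$.
\end{thm}

For bounded smooth $f$ with bounded gradient one has
\begin{equation}\label{transport}
dP_tf(x)=\E[df(X_t)\circ W_t],\qquad \Vert W_t\Vert\leq e^t,
\end{equation}
where $X_0=x$ and $W_t$ is the damped parallel transport (\cite{Wang}, Chapter 2). We recall the standard consequences \cite{BGL}. Let $\Psi(z)=z^2$ and $f$ be bounded, or $\Psi(z)=z\log z$ and $f$ be bounded and non-negative. Put
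\[ V(\sigma)=P_\sigma\Psi(P_{T-\sigma}f)(x)-\Psi(P_Tf(x)). \]
Then $V'(\sigma)=P_\sigma(\Psi''(P_{T-\sigma}f)|\nabla P_{T-\sigma}f|^2)(x)$, and $e^{2\sigma}V'(\sigma)$ is non-decreasing by (\ref{transport}). Hence for $0<\sigma\leq T$,
\begin{equation}\label{convex}
\tfrac12\Psi''(P_Tf(x))|\nabla P_Tf(x)|^2\leq V(\sigma)/a(\sigma)\leq V(T)/a(T).
\end{equation}
The same monotonicity and Theorem \ref{harnack} give
\begin{equation}\label{poincare}
V(T)\leq Cn\int_0^{T/n}P_T\big(\Psi''(P_tf)|\nabla P_tf|^2\big)(x)\,dt.
\end{equation}
From (\ref{convex}) we get $|\nabla P_tf|\leq\Vert f\Vert_\infty/\sqrt t$ and
\begin{equation}\label{tv}
\TV(p_t(x,\cdot),p_t(y,\cdot))\leq d(x,y)/(2\sqrt t).
\end{equation}

\begin{lem}\label{tails}
\rm Let $X_0=x$. Then $\E\exp(d(x,X_t)^2/10t)\leq e^n$. Let $\omega(y)$ be the relative entropy, with respect to $p_{T/2}(y,\cdot)$, of the law of $X_{T/2}$ given $X_T=y$. Then
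\[ \E e^{\omega(X_T)/5}\leq e^{2n},\qquad T|\nabla_y\log p_T(x,y)|^2\leq4\omega(y). \]
In particular $T|\nabla\log p_T(x,\cdot)|^2(X_T)$ has $L^2$ norm at most $Cn$.
\end{lem}

\begin{proof}
Let $d=d(x,\cdot)$. Laplacian comparison gives $\Delta d^2\leq3n+d^2$. So with $\beta(\sigma)=1/(5\sigma+5t)$, the function $\exp(\beta(\sigma)d^2-3n\int_0^\sigma\beta)$ satisfies $\partial_\sigma+\Delta\leq0$ on $[0,t]$. This gives the first bound.

The relevant conditional law has density $f(z)=p_{T/2}(x,z)/p_T(x,y)$ with respect to $p_{T/2}(y,\cdot)$. By Theorem \ref{harnack}, $\log f(z)\leq n+d(y,z)^2/T$. The second bound follows from the first and Jensen's inequality. The third is (\ref{convex}) for $f$ at the point $y$.
\end{proof}

\subsection{Dimension at a given scale}

Set $S_t(x,z)=\nabla_x\log p_t(x,z)$ and
\[ \Theta_t(x)=a(t)\int S_t\otimes S_t\;p_t(x,z)\,dz,\qquad D_t=\tr\Theta_t,\qquad q_t=\tr\Theta_t(1-\Theta_t). \]
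This is the normalized Fisher metric of the heat kernel. It was recently used to study volume growth \cite{Ge,Ko}, and its monotonicity appears for Ricci flows in \cite{CK}. If $M$ looks like $\mathbb{R}^k$ at scale $\sqrt t$, one should think of $\Theta_t$ as the projection onto $\mathbb{R}^k$. The second part of the next lemma refines Stam's inequality \cite{Stam}.

\begin{lem}\label{theta}
\rm For $s\leq T$ one has $0\leq\Theta_T\leq\Theta_s\leq1$. Moreover,
\[ 2D_{2t}\leq\tfrac32D_t+\tfrac12e^{2t}P_t(D_t-q_t/2). \]
\end{lem}

\begin{proof}
The number $\langle\Theta_Tv,v\rangle$ is the supremum of $a(T)(\partial_vP_Tf)^2/\Var f(X_T)$ over bounded $f$. Write $P_Tf=P_s(P_{T-s}f)$. The first assertion then follows from (\ref{convex}).

For the second, fix $x$ and a smooth compactly supported $f:M\to T_xM$. Put $u=P_tf$, $\Sigma=du(X_t)$, $\ell=\tr dP_{2t}f(x)$, and
\[ \alpha=\Var u(X_t)/a(t),\qquad\beta=\E\Var(f(X_{2t})\mid X_t)/a(t). \]
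We have $\ell=\E\tr(\Sigma W_t)$ by (\ref{transport}), $\alpha\leq e^{2t}\E|\Sigma|^2$ by the monotonicity of $e^{2\sigma}V'$, and $2\ell\leq D_t(x)+\alpha$ by Cauchy--Schwarz. Cauchy--Schwarz at the point $X_t$ gives, for every linear map $Y:T_xM\to T_{X_t}M$,
\[ 2\tr(\Sigma Y)\leq\Var(f(X_{2t})\mid X_t)/a(t)+\tr(Y^*\Theta_t(X_t)Y). \]
Take $Y=(W_t+\Sigma^*)/2$ and diagonalize $\Theta_t(X_t)$. For $\theta\in[0,1]$ and real $w,z$,
\[ \theta(w+z)^2\leq2z^2+\frac{2\theta}{2-\theta}w^2\leq2z^2+2\Big(\theta-\frac{\theta(1-\theta)}2\Big)w^2. \]
Therefore
\[ \ell+\tfrac12e^{-2t}\alpha\leq\beta+\tfrac12e^{2t}P_t(D_t-q_t/2)(x). \]
Adding $1+e^{-2t}/2$ times the inequality $2\ell\leq D_t(x)+\alpha$ yields
\[ (3+e^{-2t})\ell-(\alpha+\beta)\leq\tfrac32D_t(x)+\tfrac12e^{2t}P_t(D_t-q_t/2)(x). \]
Let $f$ tend to $2a(t)S_{2t}(x,\cdot)$ in $L^2(p_{2t}(x,\cdot))$. The left side tends to $2D_{2t}(x)$.
\end{proof}

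The next lemma says that a direction lost at one scale is not seen by the heat kernel at much larger scales.

\begin{lem}\label{tilt}
\rm Let $s\leq T/2$ and let $B$ be a symmetric operator on $T_yM$ with $0\leq B\leq1$ and $B\Theta_s(y)B\leq\theta$. With $\omega=\omega(y)$ as in Lemma \ref{tails},
\[ T|B\nabla_y\log p_T(x,y)|^2\leq C\omega\big(\theta+(s\omega/T)^{1/3}\big). \]
\end{lem}

\begin{proof}
For a unit vector $v$, consider $U=\sqrt{a(s)}\langle S_s(y,\cdot),Bv\rangle$ under the law $p_s(y,\cdot)$. It has mean zero and variance $\leq\theta$. If $\rho$ is a bounded probability density of relative entropy $\kappa$, then $\E[\rho U]\leq\sqrt{2\kappa}$ by (\ref{convex}). By the Gibbs variational principle $\E e^{zU}\leq e^{z^2/2}$ for all real $z$, and so $\log\E e^{zU}\leq z^2\theta/2+Cz^3$ for $z\in[0,1]$. Thus
\[ \E[\rho U]\leq\kappa/z+z\theta/2+Cz^2. \]
For $0<\kappa\leq1$ choose $z^2=\kappa/(\theta+\kappa^{1/3})$. This gives
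\[ \E[\rho U]\leq C\sqrt{\kappa(\theta+\kappa^{1/3})}, \]
and for the other values of $\kappa$ this follows from the bound $\sqrt{2\kappa}$.

Now take $\rho=p_{T-s}(x,\cdot)/p_T(x,y)$. Then $\E[\rho U]=\sqrt{a(s)}\langle\nabla_y\log p_T(x,y),Bv\rangle$, and $\kappa\leq a(s)\omega/a(T/2)$ by (\ref{convex}). Maximize over $v$.
\end{proof}

\subsection{Covers and gaps}

Let $N\to M$ be a regular cover with abelian deck group $\Lambda$. The displacement $|\lambda|_y=d(\tilde y,\lambda\tilde y)$ depends only on the projection $y\in M$ of $\tilde y$. Let $\Lambda(y,r)$ be generated by the elements with $|\lambda|_y\leq r$. For a small universal constant $c$, to be fixed in Section 3, set
\[ \tau=cn^{-2},\qquad t_*=\tau n^{-4},\qquad R=100n,\qquad r_j=\tfrac12\sqrt{t_*}\,R^{-j-1}\quad(j\geq0), \]
and
\[ E_j=\{y\in M:\Lambda(y,r_j)\neq\Lambda(y,Rr_j)\}. \]
The following is a quantitative substitute for the gap at regular points used in \cite{Z}.

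\begin{prop}\label{gaps}
\rm For all $o\in M$ and $\sigma\in[\tau,3\tau]$, one has $\sum_jP_\sigma1_{E_j}(o)\leq Cn^2\log n$.
\end{prop}

For an intermediate cover $N'\to M$ and $x\in N'$, consider the entropy of the position in the fiber,
\[ h(x,T)=\int_{N'}p^{N'}_T(x,z)\log\frac{p^M_T(x,z)}{p^{N'}_T(x,z)}\,dz\geq0. \]
It is the difference between the entropies of the two heat kernels. Since $p^M$ is the sum of $p^{N'}$ over the fibers, the logarithmic gradients of $p^M$ are conditional expectations of those of $p^{N'}$. Hence $\Theta^{N'}\geq\Theta^M$. Write $e_s=D^{N'}_s-D^M_s\geq0$ for the excess of dimension, and
\[ \xi^{N'}(x,z)=\nabla_z\log p_T^{N'}(x,z)-\nabla_z\log p_T^M(x,z). \]
Then
\begin{equation}\label{entropy}
\partial_Th(x,T)=\E|\xi^{N'}(x,X_T)|^2\leq\frac{Cn}T,\qquad
\int_0^TP_{T-s}e_s(x)\frac{ds}{a(s)}\leq h(x,T).
\end{equation}
The first formula is de Bruijn's identity on both spaces, together with Lemma \ref{tails}. For the second, integrate $V'$ with $\Psi(z)=z\log z$ and $f=p_t(\cdot,y)$, then integrate in $y$, and subtract the results for $N'$ and $M$. This shows that the integral over $[t,T]$ equals $h(x,T)-P_{T-t}h(\cdot,t)(x)\leq h(x,T)$.

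\begin{lem}\label{jump}
\rm There is a universal $C_1\geq1$ such that if $y\in E_j$ and $x$ is a lift of $y$ to $N'=N/\Lambda(y,r_j)$, then
\[ h\big(x,r_j^2/(C_1n)\big)\leq1/100,\qquad h(x,4R^2r_j^2)\geq1/2. \]
\end{lem}

\begin{proof}
There is another lift $x'$ of $y$ within $Rr_j$ of $x$. As $\log(1+z)\geq\min(1,z)\log2$,
\[ h(x,T)\geq\big(1-\TV(p_T(x,\cdot),p_T(x',\cdot))\big)\log2. \]
The lower bound follows from (\ref{tv}).

Now let $T=r_j^2/(C_1n)$, $p=p^{N'}_T(x,\cdot)$, $\bar p=p^M_T(x,\cdot)$ and $d=d(x,\cdot)$. The ball $B=B(x,r_j/2)$ projects injectively, so
\[ \int_Bp\log(\bar p/p)\leq\int_B(\bar p-p)\leq\int_{B^c}p. \]
Integrating Theorem \ref{harnack} over a ball gives $\bar p\leq C^n/\mathrm{vol}\,B(x,\sqrt T)$. By Bishop--Gromov, $I:=\int_{N'}\bar pe^{-d^2/T}\leq(Cn)^n$. Applying $\log z\leq z$ to $z=\bar pe^{-d^2/T}/(200Ip)$ we get
\[ \int_{B^c}p\log(\bar p/p)\leq\frac1{200}+\int_{B^c}\Big(\frac{d^2}T+Cn\log n\Big)p. \]
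On $B^c$ one has $d^2/T\geq C_1n/4$. By Lemma \ref{tails}, the integrals over $B^c$ on the right sides of these two estimates sum to less than $1/200$ if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gaps}:]
Let $\nu$ be the measure with density $\varrho=p_\sigma(o,\cdot)$. The quantities $\Theta,D,q$ refer to $M$. Since $\TV(\nu P_t,\nu)\leq Cnt/\tau$, Lemma \ref{theta} gives
\[ \int q_t\,d\nu\leq8\int(D_t-D_{2t})\,d\nu+Cn^2t/\tau. \]
As $D_t\in[0,n]$ is monotone, it follows that
\begin{equation}\label{qsum}
\int_0^{t_*}\!\!\int q_t\,d\nu\,\frac{dt}t\leq Cn.
\end{equation}

For $s\leq T\leq t_*$ and $x,z\in N$, put $G(x,z)=T|\Theta_s(z)\xi^N(x,z)|^2$. Let $\mathcal{H}(x,T,s)=\E G(x,X_T)$, which is a function of $x\in M$. If we fix $z$ and integrate in $x$ instead, the symmetry of the heat kernel and Lemma \ref{theta} give
\begin{align*}
\int_NG(x,z)p_T^N(z,x)\,dx&=\frac T{a(T)}\tr\Theta_s^2(\Theta^N_T-\Theta_T)\\
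&\leq\tr\Theta_s(1-\Theta_T)\leq(D_s-D_T+q_T)(z).
\end{align*}
To exchange the two variables, use $G\leq\min(G,b)+G^2/b$ and
\[ \varrho(x)\leq2\varrho(z)+2\big(\sqrt{\varrho(x)}-\sqrt{\varrho(z)}\big)^2. \]
By Lemma \ref{tails} and the spectral theorem, $\E G^2\leq Cn^2$ and
\[ \iint_{M\times M}\big(\sqrt{\varrho(x)}-\sqrt{\varrho(z)}\big)^2p_T(x,z)\leq2T\int|\nabla\sqrt\varrho|^2\leq CnT/\tau. \]
With $b=\sqrt{n\tau/T}$ we obtain
\begin{equation}\label{hor}
\int\mathcal{H}(\cdot,T,s)\,d\nu\leq2\int(D_s-D_T+q_T)\,d\nu+Cn^{3/2}\sqrt{T/\tau}.
\end{equation}

Let $L=\log(4C_1nR^2)\leq C\log n$ and $m=A^2nL$, with $A\geq1$ a universal constant chosen below. Define
\[ \Phi(x,T)=\frac1m\int_{Te^{-2m}}^{Te^{-m}}\big(\mathcal{H}(x,T,s)+An\,P_Tq_s(x)\big)\frac{ds}s. \]
For $u\leq2m$, monotonicity gives $\int_0^{t_*}(D_{Te^{-u}}-D_T)\,dT/T\leq2mn$. Also $\int P_Tq_s\,d\nu\leq\int q_s\,d\nu+Cn^2T/\tau$. So (\ref{qsum}) and (\ref{hor}) imply
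\begin{equation}\label{budget}
\int_0^{t_*}\!\!\int\Phi\,d\nu\,\frac{dT}T\leq Cmn.
\end{equation}

The function $\Phi$ controls all intermediate covers at once. Fix one such cover $N'$, a point $x\in N'$, and $s\in[Te^{-2m},Te^{-m}]$. Decompose
\[ \xi^{N'}=\Theta_s\xi^{N'}+(1-\Theta_s)\xi^{N'}. \]
As $\xi^{N'}$ is a conditional expectation of $\xi^N$, we have $T\E|\Theta_s\xi^{N'}|^2\leq\mathcal{H}(x,T,s)$. The second summand has no larger second moment than $(1-\Theta_s)\nabla\log p_T^{N'}(x,\cdot)$. To the latter we apply Lemma \ref{tilt} on $N'$, with $B=1-\Theta_s$ and $\theta=\min(1,q_s+e_s)$. By Lemma \ref{tails},
\[ \E[\omega\theta]\leq15An\,\E\theta+Ce^{-An},\qquad\E\omega^{4/3}\leq Cn^{4/3}. \]
Therefore
\[ T\partial_Th\leq2\mathcal{H}(x,T,s)+CAn\,P_T(q_s+e_s)(x)+Ce^{-An}+Cn^{4/3}e^{-m/3}. \]
Let $T'=(1+1/n)T$. Theorem \ref{harnack} gives $P_Te_s\leq CP_{T'-s}e_s$. By (\ref{entropy}), the integral of $P_Te_s(x)\,ds/s$ over our range of $s$ is at most $Ch(x,T')\leq C(h(x,T)+1)$. Averaging in $s$ yields
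\[ T\partial_Th(x,T)\leq C\Phi(x,T)+\frac C{AL}\big(h(x,T)+1\big). \]
Fix $A$ so that the last coefficient is at most $1/(100L)$.

If $y\in E_j$, integrate this inequality for the cover of Lemma \ref{jump} over the interval $I_j=[r_j^2/(C_1n),4R^2r_j^2]\subset(0,t_*]$, whose logarithmic length is $L$. Since $h$ is non-decreasing in $T$, we find
\[ \int_{I_j}\Phi(y,T)\frac{dT}T\geq\frac1C. \]
Each $T$ belongs to at most $C$ of the intervals $I_j$, so the result follows from (\ref{budget}).
\end{proof}

\subsection{Moving short loops}

In \cite{KW} and \cite{CN}, small scale geometry is carried from point to point by flows with integral Hessian bounds. We use an infinitesimal version of this idea. The vector fields come from the metric of Gigli--Mantegazza \cite{GM} (see also \cite{KZ}), and the estimate is a commutator bound of the kind used in \cite{AT}.

Let $N\to M$ and $\Lambda$ be as above and fix $s\leq1/100$. For $\lambda\in\Lambda$, define functions on $M$ by
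\[ F_\lambda(y)=\frac1s\int_s^{2s}\TV\big(p^N_\sigma(\tilde y,\cdot),p^N_\sigma(\lambda\tilde y,\cdot)\big)\,d\sigma,\qquad b_\lambda=\max(0,\tfrac12-F_\lambda). \]
Clearly $|F_{\lambda\gamma}-F_\lambda|\leq F_\gamma$. By (\ref{tv}), $F_\lambda$ is $s^{-1/2}$-Lipschitz. By (\ref{tv}) and Lemma \ref{tails},
\begin{equation}\label{size}
F_\lambda(y)\leq\frac{|\lambda|_y}{2\sqrt s},\qquad b_\lambda(y)>0\ \Longrightarrow\ |\lambda|_y\leq13\sqrt{ns}.
\end{equation}
In particular, locally only finitely many $b_\lambda$ are non-zero.

\begin{prop}\label{move}
\rm There is a measurable $\vartheta:M\times(0,\tau]\to[0,\infty)$ with $\int_0^\tau\vartheta(x,t)\,dt\leq Cn^2$ for every $x$, and with the following property. For each $(x,t)$ there is a field of linear maps $\Xi(y):T_yM\to T_xM$ such that
\[ \nabla P_tw(x)=P_t(\Xi\nabla w)(x) \]
for all bounded Lipschitz $w$, and $K:=\sup_\lambda|\Xi\nabla b_\lambda|$ satisfies $P_t(K^2)(x)\leq\vartheta(x,t)$.
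\end{prop}

\begin{proof}
For $u\in C_c^\infty(M)$ and $\sigma\in[0,3s]$, write $u_\sigma=P_{3s-\sigma}u$. Consider the non-negative bilinear form
\[ \hat\Gamma(u,f)=\langle\Hess u,\Hess f\rangle+\mathrm{Ric}(\nabla u,\nabla f)+\langle\nabla u,\nabla f\rangle. \]
By Bochner's formula,
\begin{equation}\label{bochner}
B:=2\int_0^{3s}e^{2\sigma}P_\sigma\hat\Gamma(u_\sigma,u_\sigma)\,d\sigma\leq e^{6s}P_{3s}|\nabla u|^2-|\nabla u_0|^2.
\end{equation}
We first show that for all $\lambda$, almost everywhere,
\begin{equation}\label{commutator}
|\langle\nabla u_0,\nabla F_\lambda\rangle|\leq C\sqrt{nB/s}.
\end{equation}

Fix $y\in N$, $\sigma'\in[s,2s]$ and $f\in C^\infty_c(N)$ with $|f|\leq1$. Put $f_\sigma=P_{\sigma'-\sigma}f$ and $J(\sigma)=P_\sigma\langle\nabla u_\sigma,\nabla f_\sigma\rangle(y)$. Then $(e^{2\sigma}J)'=2e^{2\sigma}P_\sigma\hat\Gamma(u_\sigma,f_\sigma)(y)$. Cauchy--Schwarz and the analogue of (\ref{bochner}) for $f$ give
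\[ |J(0)-e^sJ(s/2)|\leq C\sqrt{B(y)}\,\Vert\nabla f_{s/2}\Vert_\infty\leq C\sqrt{B(y)/s}. \]
On $[s/2,\sigma']$ we use instead the identity
\[ \langle\Hess u,\Hess f\rangle+\mathrm{Ric}(\nabla u,\nabla f)=\dv(\Hess u\,\nabla f)-\langle\nabla\Delta u,\nabla f\rangle. \]
It gives
\[ J'(\sigma)=-2P_\sigma\big(\Hess u_\sigma(\nabla\log p_\sigma(y,\cdot),\nabla f_\sigma)\big)(y)-\frac d{d\sigma}P_\sigma(f_\sigma\Delta u_\sigma)(y). \]
The function $\sigma\mapsto P_\sigma|\Delta u_\sigma|(y)$ is non-decreasing. Averaging it over $[2s,3s]$ shows that it is at most $\sqrt{nB(y)/s}$ for $\sigma\leq2s$. Together with Lemma \ref{tails}, this yields
\[ |J(0)-e^sJ(\sigma')|\leq C\sqrt{\frac ns}\Big(\sqrt{B(y)}+\int_{s/2}^{\sigma'}\frac{(P_\sigma|\Hess u_\sigma|^2(y))^{1/2}}{\sqrt{\sigma'-\sigma}}\,d\sigma\Big). \]
The supremum of the left side over $f$ is the $L^1$ norm of
\[ \mathcal{R}_{y,\sigma'}=\langle\nabla u_0(y),\nabla_y\rangle\,p_{\sigma'}(y,\cdot)+e^s\dv\big(p_{\sigma'}(y,\cdot)\nabla u_{\sigma'}\big). \]
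Hence the average of $\Vert\mathcal{R}_{y,\sigma'}\Vert_1$ over $\sigma'\in[s,2s]$ is at most $C\sqrt{nB(y)/s}$.

Let $\rho=p_{\sigma'}(y,\cdot)-p_{\sigma'}(\lambda y,\cdot)$. Since $u$ is $\Lambda$-invariant, the derivative of $\rho$ as $y$ moves along $\nabla u_0$ is
\[ \mathcal{R}_{y,\sigma'}-\mathcal{R}_{\lambda y,\sigma'}-e^s\dv(\rho\nabla u_{\sigma'}). \]
The last term does not contribute to the derivative of $\Vert\rho\Vert_1$, because it vanishes almost everywhere on $\{\rho=0\}$ and $\int\dv(|\rho|\nabla u_{\sigma'})=0$. This proves (\ref{commutator}).

Now fix a unit vector $v\in T_xM$. By (\ref{transport}) and the Riesz theorem, there is a vector field $Y$ in the $L^2(p_t(x,\cdot))$-closure of the gradients of test functions such that $\partial_vP_tw(x)=P_t\langle Y,\nabla w\rangle(x)$. This identity extends to bounded Lipschitz $w$, and
\[ g_v(t):=e^{-2t}P_t|Y|^2(x)=\sup_{u\in C_c^\infty}\big(2\partial_vP_tu(x)-e^{2t}P_t|\nabla u|^2(x)\big)\in[0,1]. \]
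Expanding the square and using (\ref{bochner}), we have at $x$
\[ e^{-2t}P_t|Y-e^{2t}\nabla u_0|^2+e^{2t}P_tB\leq g_v(t)-\big(2\partial_vP_{t+3s}u-e^{2t+6s}P_{t+3s}|\nabla u|^2\big). \]
The infimum of the right side over $u$ is $g_v(t)-g_v(t+3s)$, which is therefore non-negative. By (\ref{commutator}) and the Lipschitz bound on $F_\lambda$,
\[ \sup_\lambda|\langle Y,\nabla b_\lambda\rangle|^2\leq\frac Cs\big(|Y-e^{2t}\nabla u_0|^2+nB\big). \]
So the left side has $p_t(x,\cdot)$-integral at most $Cn(g_v(t)-g_v(t+3s))/s$.

Let $v$ run through an orthonormal basis. Take the corresponding fields $Y$ as the components of $\Xi$, and the sum of the last bounds as $\vartheta$. Finally, $\int_0^\tau(g_v(t)-g_v(t+3s))\,dt\leq3s$.
\end{proof}

\subsection{Groups}

We need an elementary count, the theorem of \cite{KW}, and a consequence of the classification of finite simple groups.

\begin{lem}\label{count}
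\rm Let an abelian group $Q$ act by isometries on a manifold in $\mathfrak{M}_{Ric}(n,-1)$, and assume $|\lambda|_y>r$ for all $\lambda\neq1$. Let $r\leq\rho\leq1/(10\sqrt n)$, and let $\mathcal{A}\subset Q$ consist of elements with $|\lambda|_y\leq\rho$. Then $\#\mathcal{A}\leq(C\rho/r)^n$, and $\langle\mathcal{A}\rangle$ is generated by at most $Cn\log(n\rho/r)$ elements of $\mathcal{A}$.
\end{lem}

\begin{proof}
The first bound is Bishop--Gromov. Suppose none of $\lambda_1,\ldots,\lambda_k\in\mathcal{A}$ lies in the group generated by the previous ones. Then their $2^k$ subproducts are distinct and move $y$ at most $k\rho$. So $2^k\leq(3k\rho/r)^ne^{(k+1)/10}$, which gives the second bound.
\end{proof}

\begin{thm}\label{KW}
\rm (Kapovitch--Wilking \cite{KW}, Theorem 1) For each $n$ there are $\varepsilon_0>0$ and $I_0\in\mathbb{N}$ such that if $M\in\mathfrak{M}_{Ric}(n,-(n-1))$ and $\varepsilon\leq\varepsilon_0$, then $\Gamma_\varepsilon(M,o)$ has a nilpotent subgroup of index $\leq I_0$.
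\end{thm}

\begin{lem}\label{simple}
\rm Every non-abelian finite simple group $S$ has a subquotient $A\rtimes P$, with $A$ abelian and $P\neq1$ acting faithfully on $A$, such that $\gcd(|A|,|P|)=1$ and $\log|S|\leq C(\log|P|)^3$.
\end{lem}

\begin{proof}
A minimal non-nilpotent subgroup gives such a subquotient with $|P|\geq2$. This handles any finite list of groups. The alternating group of degree $k$ contains $(\mathbb{Z}/3)^j\rtimes(\mathbb{Z}/2)^{j-1}$ with $j=\lfloor k/3\rfloor$, which handles the alternating groups.

By the classification it remains to consider $S$ of Lie type, of rank $l$ over $\mathbb{F}_q$. We use standard facts from \cite{GLS}. One has $\log|S|\leq Cl^2\log q$. For large $l$, the Weyl group involves an alternating group of degree $\geq l/C$, giving a subquotient with $\log|P|\geq l/C$. For large $q$, the group $S$ involves $PSL_2(q')$ with $q'\geq q$, or it is the Suzuki group over $\mathbb{F}_q$. A Borel subgroup of that group gives a subquotient with $|P|\geq(q-1)/2$. Choose the largest $P$ available.
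\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{abelian}:]
Let $M=N/\Lambda$, on which $H$ acts, and denote the image of $o$ again by $o$. Set
\[ \nu=p_\tau(o,\cdot),\qquad t_1=\tau/n,\qquad\nu'=\frac1{3t_1}\int_\tau^{\tau+3t_1}p_\sigma(o,\cdot)\,d\sigma. \]
By Theorem \ref{harnack}, $\nu\leq C\nu'$. Call $j$ \emph{good} if $\nu'(E_j)\leq c'n^{-8}$, where $c'$ is a small universal constant. By Proposition \ref{gaps}, at most $J:=Cn^{10}\log n$ indices are not good.

\begin{center}
\textbf{Claim 1:} For good $j$, there is an $H$-invariant $\Lambda_j\leq\Lambda$ such that\\ $\Lambda(y,r_j)=\Lambda_j$ on a set of $\nu$-measure $\geq0.99$.
\end{center}

Write $E=E_j$ and define the functions $b_\lambda$ with $s=16r_j^2$. Split $M\setminus E$ into two non-empty sets $U_0,U_1$, each a union of level sets of $y\mapsto\Lambda(y,r_j)$. If $y\in U_0$ and $y'\in U_1$, then some $\lambda$ moves one of these points at most $r_j$ and the other more than $Rr_j$. By (\ref{size}), $|b_\lambda(y)-b_\lambda(y')|\geq3/8$. So the Lipschitz function
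\[ w(y)=\min\Big(1,\ 3\inf_{y'\in U_0}\sup_\lambda|b_\lambda(y)-b_\lambda(y')|\Big) \]
equals $0$ on $U_0$ and $1$ on $U_1$. In the notation of Proposition \ref{move}, $|\Xi\nabla w|\leq3K1_E$ almost everywhere. Hence $|\nabla P_tw|^2\leq9\vartheta(\cdot,t)P_t1_E$, and (\ref{poincare}) gives
\[ \nu(U_0)\nu(U_1)\leq\Var_\nu w\leq Cn^3\int\sup_{t\leq t_1}P_t1_E\,d\nu. \]

To bound the supremum, note that $P_t1_E\leq\frac{Cn}{2t}\int_0^{2t}P_u1_E\,du$ by Theorem \ref{harnack}. For Brownian motion starting at $o$, let
\[ \mathcal{M}(\sigma)=\sup_{t\leq2t_1}\frac1t\int_\sigma^{\sigma+t}1_E(X_u)\,du. \]
Theorem \ref{harnack} and the Markov property give $\int\sup_tP_t1_E\,d\nu\leq Cn\,\E\mathcal{M}(\sigma)$ for every $\sigma\in[\tau,\tau+t_1]$. Average in $\sigma$ and apply the $L^2$ Hardy--Littlewood inequality on each path. We get
\[ \nu(U_0)\nu(U_1)\leq Cn^4\nu'(E)^{1/2}. \]
For small $c'$, this is at most $1/1000$ for every splitting, and $\nu(E)\leq1/1000$. It follows that a single level set has measure $\geq0.99$. Call its value $\Lambda_j$.

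Finally, $\Lambda(hy,r)=h\Lambda(y,r)h^{-1}$ for $h\in H$. By (\ref{tv}), each generator of $H$ changes $\nu$ by less than $1/100$ in total variation. So it normalizes $\Lambda_j$, and Claim 1 is proved.

The groups $\Lambda_j$ decrease with $j$ and are eventually trivial. Together with $\Lambda$, they form the required series. Let $i<j$ be consecutive good indices with $\Lambda_i\neq\Lambda_j$, and put $g=j-i$. Then $g\geq2$, since otherwise $\nu(E_j)\geq0.98$. Thus the sum of all these numbers $g$ is at most $2J$.

\begin{center}
\textbf{Claim 2:} The group $Q=\Lambda_i/\Lambda_j$ is generated by $Cng\log n$ elements,\\ each with an $H$-orbit of size at most $\exp(Cng\log n+Cn^5\log^2n)$.
\end{center}

We work on the cover $N/\Lambda_j\to M$. Let $U\subset M$ be the set where $\Lambda(y,r_i)=\Lambda_i$ and $\Lambda(y,r_j)=\Lambda_j$, so $\nu(U)\geq0.98$. At points of $U$, the group $Q$ is generated by elements of displacement $\leq r_i$, and its non-trivial elements have displacement $>r_j$.

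Put $\beta=\lceil n\log n\rceil+2$. Define the functions $b_\lambda$ with $\sqrt s=C_2\beta r_i$, where $C_2$ is a large universal constant. We take $c$ small enough that $\rho:=13\sqrt{ns}\leq1/(10\sqrt n)$. For each $y\in M$, define a probability distribution on $Q$ by
\[ w_\lambda(y)=b_\lambda(y)^\beta\Big/\sum_{\gamma\in Q}b_\gamma(y)^\beta. \]
Let $k_0$ be the number of $\lambda\in Q$ with $|\lambda|_y\leq\sqrt s/2$. These elements have $b_\lambda(y)\geq1/4$. By (\ref{size}) and Bishop--Gromov, at most $(Cn)^nk_0$ of the numbers $b_\lambda(y)$ are non-zero. H\"older's inequality then gives, at every point of $M$,
\begin{equation}\label{holder}
\sum_Qb_\lambda^{\beta-1}\leq\sum_Qb_\lambda^{\beta-2}\leq16(Cn)^{2n/\beta}\sum_Qb_\lambda^\beta\leq C\sum_Qb_\lambda^\beta.
\end{equation}

This has two consequences. First, $\sum_\lambda|w_{\lambda\gamma}-w_\lambda|\leq C\beta F_\gamma$. For large $C_2$, this is at most $1/10$ whenever $|\gamma|_y\leq r_i$. So for $y\in U$, every proper subgroup of $Q$ has $w(y)$-mass at most $0.55$.

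Second, the functions $w_\lambda$ are Lipschitz and $\sum_\lambda|\Xi\nabla w_\lambda|^2/w_\lambda\leq C\beta^2K^2$. By Proposition \ref{move} and Cauchy--Schwarz,
\[ \sum_\lambda\frac{|\nabla P_tw_\lambda|^2}{P_tw_\lambda}\leq C\beta^2\vartheta(\cdot,t). \]
Let $\pi_\lambda=\int w_\lambda\,d\nu$. Summing (\ref{poincare}) over $\lambda$, with $\Psi(z)=z\log z$, we obtain
\[ \int\sum_\lambda w_\lambda\log\frac{w_\lambda}{\pi_\lambda}\,d\nu\leq Cn^3\beta^2=:\mathcal{I}. \]

Choose $y$ with law $\nu$, and then $\lambda$ with law $w(y)$. The negative part of $\log(w_\lambda(y)/\pi_\lambda)$ has mean at most $1$. So with probability $\geq0.99$,
\[ \pi_\lambda\geq e^{-100(\mathcal{I}+1)}w_\lambda(y). \]
For $y\in U$, Lemma \ref{count} bounds the size of the support of $w(y)$ by $Z_1=(C\rho/r_j)^n$. So with probability $\geq0.96$, we have $y\in U$ and
\[ \pi_\lambda\geq1/Z_2,\qquad\text{where }Z_2=100Z_1e^{100(\mathcal{I}+1)}. \]
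In particular, for some $y\in U$ the elements satisfying this inequality have $w(y)$-mass greater than $0.55$. Those in the support of $w(y)$ therefore generate $Q$. By Lemma \ref{count}, $Cng\log n$ of them suffice.

Let $\lambda$ be one of these elements. Equivariance and (\ref{tv}) give
\[ |\pi_{h\lambda h^{-1}}-\pi_\lambda|\leq d(o,ho)/\sqrt\tau. \]
As $\log Z_2\leq Cn^{12}$, we may assume $Z\geq10Z_2^2/\sqrt\tau$. Then $\pi_{h\lambda h^{-1}}\geq1/(2Z_2)$ for all $h\in H$ of word length $\leq2Z_2+1$. Since $\sum\pi_\lambda=1$, these words produce at most $2Z_2$ conjugates. The set of conjugates grows strictly with the word length until it becomes $H$-invariant, so the whole orbit has at most $2Z_2$ elements. Claim 2 follows.

It remains to treat $\Lambda/\Lambda_{j_0}$, where $j_0\leq J$ is the first good index. Let $\rho_0=\sqrt{10\tau(n+1)}$, and take $c$ small enough that $3\rho_0\leq1/(10\sqrt n)$. By Lemma \ref{tails}, there is $y$ within $\rho_0$ of $o$ with $\Lambda(y,r_{j_0})=\Lambda_{j_0}$. Apply Lemma \ref{count} at $y$, on the manifold $N/\Lambda_{j_0}$. It shows that at most $Z_3=(C\rho_0/r_{j_0})^n$ elements of $\Lambda/\Lambda_{j_0}$ move $o$ at most $\rho_0$, and that $CnJ\log n$ of the given generators suffice to generate this group. We may assume $(2Z_3+3)/Z\leq\rho_0$. Then the word length argument shows that each of these generators has an $H$-orbit of size $\leq Z_3$.

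The elements of $H$ acting trivially on all factors are those fixing all the generators found above. The logarithm of their index is at most
\[ Cn^2J^2\log^2n+Cn^6J\log^3n\leq Cn^{23}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}:]
Let $\Gamma=\Gamma_\varepsilon(M,o)$ with $\varepsilon\leq\varepsilon_0$. Rescale the universal cover $\tilde M$ so that its Ricci curvature is $\geq-1$. By Theorem \ref{KW}, $\Gamma$ has a largest nilpotent normal subgroup $F$, of index at most $I=I_0!$. By Schreier's lemma, every subgroup of $\Gamma$ containing $F$ is generated by elements that move a fixed lift of $o$ at most $2I\varepsilon\sqrt{n-1}$. Choose $\varepsilon$ so that this is $\leq1/Z$, with $Z$ as in Theorem \ref{abelian}.

Apply Theorem \ref{abelian} to the manifold $\tilde M/[F,F]$, with $\Lambda=F/[F,F]$ and $H=\Gamma/[F,F]$. We get a normal subgroup $\Gamma_0\supset F$ of index $\leq Z$ in $\Gamma$ that acts trivially on the factors of a finite series of $F/[F,F]$. The lower central factors of $F$ are quotients of tensor powers of $F/[F,F]$. So $F$ lies in a finite term of the upper central series of $\Gamma_0$.

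Let $Q=\Gamma_0/F$. The Fitting subgroup of $Q$ pulls back to a nilpotent normal subgroup of $\Gamma$, so it is trivial. Hence the socle of $Q$ is a product $S_1\times\cdots\times S_k$ of non-abelian simple groups, and $Q$ embeds in the automorphism group of this product.

Take subquotients $A_i\rtimes P_i$ of $S_i$ as in Lemma \ref{simple}. Their product has the form $H'/K'$ with $F\leq K'\triangleleft H'\leq\Gamma$. Apply Theorem \ref{abelian} to $\tilde M/K'$, with $\Lambda=\prod A_i$ and $H=H'/K'$. An element of $\prod P_i$ that acts trivially on the factors of a series of $\Lambda$ does the same for a series of each $A_i$. By coprimality, such an element is trivial. Therefore $\prod|P_i|\leq Z$, and so
\[ k\leq\log_2Z,\qquad\sum_i\log|S_i|\leq C(\log Z)^3. \]
Finite simple groups are generated by two elements, so $|\mathrm{Aut}(S_i)|\leq|S_i|^2$. We conclude that
\[ [\Gamma:F]\leq Z\cdot k!\prod_i|S_i|^2\leq\exp\big(C(\log Z)^3\big)\leq\exp(Cn^{69}).\qedhere \]
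\end{proof}

\begin{proof}[Proof of Corollary \ref{nonneg}:]
After shrinking the metric, the generators of the subgroup are represented by loops of length $\leq\varepsilon$. The subgroup then lies in $\Gamma_\varepsilon(M,o)$, and we intersect it with the nilpotent normal subgroup given by Theorem \ref{main}.
\end{proof}

\end{document}
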